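\documentclass[11pt]{amsart}
\usepackage{hyperref}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\def\Gr{{\rm Gr}}
\def\Fl{{\rm Fl}}
\def\Sym{{\rm Sym}}
\def\Res{{\rm Res}}
\def\val{\operatorname{val}}
\def\ch{\operatorname{ch}}
\def\Z{{\mathbb Z}}
\def\C{{\mathbb C}}
\def\Q{{\mathbb Q}}
\def\A{{\mathbb A}}
\def\PP{{\mathbb P}}
\def\F{{\mathcal F}}
\def\K{{\mathcal K}}
\def\OO{{\mathcal O}}
\def\DD{{\mathcal D}}
\def\LL{{\mathcal L}}
\def\TT{{\mathcal T}}
\def\fg{{\mathfrak g}}
\def\fh{{\mathfrak h}}
\def\fc{{\mathfrak c}}
\def\fd{{\mathfrak d}}
\def\fm{{\mathfrak m}}

\begin{document}
\title[Affine Grassmannians and superrigidity]{Affine Grassmannians, superrigidity, and Schur positivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

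\begin{abstract}
We prove that every algebraic map between affine Grassmannians is, up to translation, induced by a homomorphism of loop groups, and we describe these homomorphisms using germs of plane curves. There is no hypothesis on the degree of the map or on the ranks of the groups. It follows that every such map preserves the Pontryagin product, and that the Schur-positive symmetric functions it attaches to affine Schubert classes always come from a representation.
\end{abstract}
\maketitle

\section{Maps of affine Grassmannians are homomorphisms}

Throughout, $G$ is a simply-connected simple algebraic group over $\C$, and $H$ is a connected reductive one. We give the two groups different loop variables. Put $\F=\C((t))$, $\K=\C((z))$ and $\OO=\C[[z]]$, so that the affine Grassmannians are
$$\Gr_G=G(\F)/G(\C[[t]]),\qquad \Gr_H=H(\K)/H(\OO).$$
Both base points are written $o$. A morphism $\Gr_G\to\Gr_H$ means a morphism of ind-schemes, that is, a compatible family of morphisms from the Schubert varieties of $\Gr_G$.

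Lam \cite{Lam2} observed that an inclusion $G\to H$ sends each Schubert class in $H_*(\Gr_G)$ to a nonnegative combination of Schubert classes in $H_*(\Gr_H)$. In particular a representation $V$ of $G$ gives a Hopf morphism
$$\eta_V:H_*(\Gr_G)\to H_*(\Gr_{SL(\infty,\C)})=\Sym$$
under which affine Schubert classes become Schur positive. He deduced the branching positivity of $k$-Schur functions, and asked how much freedom there is in the choice of the map to $\Sym$. The positivity uses only that the map of affine Grassmannians is algebraic. In this article we determine all algebraic maps.

There are more of them than there are homomorphisms $G\to H$. Let $f\in\OO[t]$ be monic, congruent to a power of $t$ modulo $z$, and such that $f(0)\neq0$. Thus $f=0$ is a germ of a plane curve containing neither axis; it may be singular, reducible, nonreduced or empty. In the finite-dimensional $\K$-algebra $A=\K[t]/(f)$ the element $t$ is a topologically nilpotent unit, so there is a natural map $\F\to A$. Let $\Res_{A/\K}G$ be the Weil restriction, whose group of $\K$-points is $G(A)$. We call a homomorphism $\rho:G(\F)\to H(\K)$ {\it standard} if it carries $G(\C[[t]])$ into $H(\OO)$ and is a composite
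$$G(\F)\longrightarrow G(A)\stackrel{\sigma}{\longrightarrow}H(\K)$$
for some such $f$ and some homomorphism of algebraic $\K$-groups $\sigma:\Res_{A/\K}G\to H_\K$. The composite makes sense with coefficients in any $\C$-algebra, so $\rho$ induces a morphism $\Gr_G\to\Gr_H$.

The maps of \cite{Lam2} have $f=t-z$. The curve $t-z^d$ gives $g(t)\mapsto g(z^d)$, the curve $t^m-z$ gives the restriction of scalars $\Gr_{SL(n,\C)}\to\Gr_{SL(mn,\C)}$, and the curve $(t-z)^2$ gives $g\mapsto\left(\begin{smallmatrix}g&g'\\0&g\end{smallmatrix}\right)$.

\begin{thm}\label{thm:main}
Let $\phi:\Gr_G\to\Gr_H$ be any morphism with $\phi(o)=o$. There is a unique standard homomorphism $\rho:G(\F)\to H(\K)$ such that $\phi(gx)=\rho(g)\phi(x)$ for all $g\in G(\F)$ and $x\in\Gr_G$.
\end{thm}

The condition $\phi(o)=o$ can always be arranged by a translation. As a consequence we answer Lam's question for all maps to $\Sym$ that arise from a morphism to an affine Grassmannian of finite rank.

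\begin{thm}\label{thm:hom}
Suppose that $H$ is also simple and simply-connected.
\begin{enumerate}
\item[(a)] A nonconstant morphism $\Gr_G\to\Gr_H$ exists if and only if there is a nontrivial homomorphism of algebraic groups $G\to H$.
\item[(b)] For every morphism $\phi:\Gr_G\to\Gr_H$ and every representation $W$ of $H$, there is a representation $V$ of $G$ with $\eta_W\circ\phi_*=\eta_V$.
\item[(c)] For every morphism $\phi$, the map $\phi_*:H_*(\Gr_G)\to H_*(\Gr_H)$ is a Hopf morphism.
\end{enumerate}
\end{thm}

The analogue of Theorem \ref{thm:main} for finite-dimensional flag varieties fails already for maps $\PP^1\to\PP^1$. The rigidity theorems we know in that setting restrict the target, as in the work of Tango \cite{Tan} and of Paranjape and Srinivas \cite{PaS}, or restrict the degree, as in Penkov and Tikhomirov's classification of linear embeddings of Grassmannians \cite{PT}. We know of no earlier classification of morphisms between affine Grassmannians. The statement resembles Margulis superrigidity \cite{Mar}, although it holds in rank one too. Factorization through a finite-dimensional algebra is the form that Borel and Tits \cite{BT} predicted for abstract homomorphisms, and that Rapinchuk \cite{Rap} established for Chevalley groups of higher rank. Those results start from a homomorphism, whereas here the main task is to produce one.

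The proof is in the spirit of the Babylonian tower theorems \cite{BV,Tyu}, in that it plays fixed numerical data against subvarieties of unbounded dimension. Section \ref{sec:lat} contains the numerical argument. In Section \ref{sec:local} we deduce that $\phi$ looks the same near every point. Our model for this step was the fact that nonzero sections of numerically flat bundles have no zeros \cite{DPS}; our bundles are not nef, so that result does not apply. We construct $\rho$ in Section \ref{sec:rho}, and return to symmetric functions in Section \ref{sec:sym}.

\section{Families of lattices}\label{sec:lat}

The following facts can be found in \cite{Fal,Kum,Zhu}. Fix a maximal torus $T\subset G$ and an Iwahori subgroup $T\subset I\subset G(\C[[t]])$, and let $\Fl=G(\F)/I$. The ind-schemes $\Gr_G$ and $\Fl$ are the direct limits of their reduced Schubert varieties. The projections $G(\F)\to\Fl$ and $H(\K)\to\Gr_H$ have sections locally in the Zariski topology. The group $G(\F)$ is generated by the root elements $x_\alpha(y)=\exp(ye_\alpha)$ with $y\in\F$. Scaling each $y$, we see that every $g\in G(\F)$ equals $\gamma(1)$ for a morphism $\gamma:\A^1\to G(\F)$ with $\gamma(0)=1$.

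Let $P_0,\ldots,P_r$ be the minimal parahoric subgroups properly containing $I$. An {\it $i$-line} is a translate of $P_i/I\simeq\PP^1$ in $\Fl$. The space $H^2(\Fl,\Q)$ has a basis of nef divisor classes $\ell_0,\ldots,\ell_r$, where $\ell_j$ has degree $\delta_{ij}$ on $i$-lines. Combinations with positive coefficients are ample. A character $\lambda$ of $T$ gives a line bundle $\LL_\lambda=G(\F)\times^I\C_\lambda$. The classes $c_1(\LL_\lambda)$ span the kernel of a linear function on $H^2(\Fl,\Q)$, the {\it level}, which is positive on every $\ell_j$.

A {\it family of lattices} $\Lambda$ in $\K^n$ over $S$ is a morphism $S\to\Gr_{GL(n,\C)}$. Let $S$ be a projective variety, let $L=\OO^n$, and choose $c$ so that $z^{c}L\subset\Lambda_x\subset z^{-c}L$ for all $x\in S$. Define a rank $n$ vector bundle and a line bundle on $S$ by
$$E=\Lambda/z\Lambda,\qquad \DD=\det(z^{-c}L/\Lambda).$$
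Up to isomorphism, $\DD$ is unchanged if $z^{-c}L$ is replaced by any lattice containing all the $\Lambda_x$.

\begin{lem}\label{lem:lat}
\begin{enumerate}
\item[(a)] If a line bundle $\mathcal M$ is a graded piece of a filtration of $E$ by subbundles, then $c_1(\mathcal M)^n=0$.
\item[(b)] The bundle $E^*\otimes\DD$ is globally generated.
\item[(c)] If $S=\PP^1$ and $\DD$ has degree $d$, then $z^d\Lambda_x\subset\Lambda_y$ for all $x,y\in S$.
\end{enumerate}
\end{lem}
\begin{proof}
The bundles $Q=z^{-c}L/\Lambda$ and $Q'=z^{-c}L/z\Lambda$ are globally generated. There are exact sequences
$$0\to E\to Q'\to Q\to0,\qquad 0\to Q\stackrel{z}{\to}Q'\to z^{-c}L/z^{1-c}L\to0,$$
and the last term is a trivial bundle. Hence $c(E)=1$ and $\det Q'\simeq\DD$. In (a), the class $(1+c_1(\mathcal M))^{-1}$ is therefore the total Chern class of a bundle of rank $n-1$, which gives the claim. For (b), the bundle $Q'^*\otimes\det Q'$ is an exterior power of $Q'$, and it surjects onto $E^*\otimes\DD$.

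For (c), let $\Lambda^+=\sum_x\Lambda_x$ and now put $Q=\Lambda^+/\Lambda$, a globally generated bundle of degree $d$. A map from $Q$ to the trivial line bundle is a constant linear form on $\Lambda^+$ vanishing on every $\Lambda_x$, so it is zero. Thus every nonzero quotient bundle of $Q$ has positive degree. Let $Q^j\subset Q$ be the saturation of $z^jQ$. These subbundles decrease strictly until they reach $0$. The map $z^j:Q\to Q^j/Q^{j+1}$ is generically surjective, so each nonzero $Q^j/Q^{j+1}$ has positive degree. Therefore $Q^d=0$, that is, $z^d\Lambda^+\subset\Lambda_y$ for all $y$.
\end{proof}

If $\lambda$ is a weight of a representation $V$ of $G$, then $\LL_\lambda$ is a graded piece of $\Lambda/t\Lambda$ for the family $\Lambda_{gI}=gV[[t]]$. So by Lemma \ref{lem:lat}(a), for each class $\nu$ of level zero there is an exponent $m$ such that $\nu^m=0$ on {\it every} projective variety mapping to $\Fl$.

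\begin{prop}\label{prop:line}
Let $\Lambda$ be a family of lattices in $\K^n$ over $\Fl$, and let $s$ be a nonzero section of $\LL_\lambda\otimes E$. For each $i$, there is an $i$-line on which $s$ has no zero.
\end{prop}
\begin{proof}
Suppose that $s$ has a zero on every $i$-line. Fix $x_0\in\Fl$ with $s(x_0)\ne0$. Choose an ample class $a$ on $\Fl$ such that $a-c_1(\LL_\lambda\otimes\DD)$ is also ample. There is a rational number $0<q<1$ for which $\nu=a-q(a+\ell_i)$ has level zero.

The affine Weyl group is infinite and its proper parabolic subgroups are finite, so it has arbitrarily long reduced words $(i_1,\ldots,i_N)$ with $i_N=i$. Let $S$ be the Bott--Samelson variety of sequences $(x_1,\ldots,x_N)$ in $\Fl$ such that $x_{k-1}$ and $x_k$ lie on a common $i_k$-line for $1\le k\le N$. It is an $N$-fold iterated $\PP^1$-bundle. We pull everything back to $S$ along $x_N$ without changing notation. Since $x_N$ is birational onto its image, $a^N>0$.

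The zero set of $s$ on $S$ misses the constant sequence $(x_0,\ldots,x_0)$ and meets every fiber of the last $\PP^1$-bundle. So it contains a prime divisor $D$ meeting every such fiber. We claim that
\begin{equation}\label{eq:nef}
[D]-\ell_i\ \text{ is nef on } S.
\end{equation}
We use the basis of \cite{LT}. Let $y_k$ be the pullback of $\ell_{i_k}$ along $x_k$; it is nef, and $y_N=\ell_i$. Given $j$, let $j'>j$ be the next index with $i_{j'}=i_j$, or $j'=N+1$ if there is none. Let $C_j\subset S$ be the curve on which $x_j=\cdots=x_{j'-1}$ runs over the $i_j$-line through $x_0$, while all other $x_k$ equal $x_0$. Then $y_k\cdot C_j=\delta_{jk}$. As $H^2(S,\Q)$ has dimension $N$, we get $[D]=\sum_j(D\cdot C_j)y_j$. Every $C_j$ contains the constant sequence, so $D\cdot C_j\geq0$. The curve $C_N$ is a fiber, so $D\cdot C_N\geq1$. This proves \eqref{eq:nef}.

Now pass to the blowup of $S$ along the zero scheme of $s$, and let $e$ be the class of the exceptional divisor. Then $e-[D]$ is effective, and $s$ spans a line subbundle of $\LL_\lambda\otimes E$ with first Chern class $e$. By Lemma \ref{lem:lat}(a) we have $(e-c_1(\LL_\lambda))^n=0$, and by Lemma \ref{lem:lat}(b) the class $a-e$ is nef. Consider the nef class
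$$b=q\,(a-e+\ell_i).$$
The difference $a-b=\nu+qe$ is the sum of a fixed class of level zero and $q(e-c_1(\LL_\lambda))$. Hence $(a-b)^m=0$ for some $m$ independent of $N$.

On the other hand, $e-\ell_i$ is the sum of an effective class and a nef class, so $a^{N-1}b\leq q\,a^N$. The Khovanskii--Teissier inequalities \cite[\S1.6]{Laz} say that nef classes on an $N$-dimensional projective variety satisfy $(a^{N-j}b^j)(a^N)^{j-1}\leq(a^{N-1}b)^j$ for $1\le j\le N$. Thus $a^{N-j}b^j\leq q^ja^N$. Choose $M$ with $(1+q^M)^m<2$, and then take $N\geq mM$. Since $a-b$ divides $a^M-b^M$,
$$0=a^{N-mM}(a^M-b^M)^m\ \geq\ a^N\Big(1-\sum_{j=1}^m\binom mjq^{jM}\Big)>0,$$
a contradiction.
\end{proof}

\section{A morphism looks the same near every point}\label{sec:local}

In this section $\phi:\Gr_G\to\Gr_H$ is a morphism that need not preserve base points. Fix $H\subset GL(n,\C)$, giving a closed embedding of $\Gr_H$ into the space of lattices. The letter $X$ denotes a $G(\C[[t]])$-stable Schubert variety of positive dimension in $\Gr_G$. The group $H_2(X)$ is generated by the Schubert line. The {\it degree} of a morphism $X\to\Gr_H$ is the degree of the pullback of $\DD$ on this line.

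Let $d$ be the degree of $\phi$. Let $M_X$ be the set of morphisms $\psi:X\to\Gr_H$ of degree $d$ with $\psi(o)=o$. The group $J=I\times H(\OO)$ acts on $M_X$ by $(p,h)\cdot\psi=h\psi p^{-1}$.

\begin{lem}\label{lem:qa}
The set $M_X$ is a (possibly reducible) quasi-affine variety, on which $J$ acts algebraically through a finite-dimensional quotient.
\end{lem}
\begin{proof}
Each point of $X$ is joined to $o$, inside $X$, by a chain of at most $\dim X$ translates of the Schubert line. By Lemma \ref{lem:lat}(c), every $\psi\in M_X$ takes values in the projective set $Y\subset\Gr_H$ of lattices between $z^{d\dim X}L$ and $z^{-d\dim X}L$. The degree determines the Hilbert polynomial of the graph of $\psi$. So $M_X$ is an open and closed subset of finite type in the scheme of based morphisms $X\to Y$ \cite[I.1]{Kol}, and we give it the reduced structure. The groups $I$ and $H(\OO)$ act on $X$ and $Y$ through finite-dimensional quotients.

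Since $X$ is integral, $\psi$ is determined by all its jets at $o$. The closed subsets of $M_X\times M_X$ on which the $k$-jets agree therefore decrease to the diagonal, and one of them equals it. For that $k$, the $k$-jet is an injective morphism from $M_X$ to a vector space. By Zariski's Main Theorem, $M_X$ is quasi-affine.
\end{proof}

The set
$$P=\{(g,h)\in G(\F)\times H(\K)\mid \phi(go)=ho\}$$
is a principal $J$-bundle over $\Fl$. We record the behavior of $\phi$ near $go$ by
$$\kappa_X:P\to M_X,\qquad \kappa_X(g,h)=h^{-1}\phi\, g|_X.$$
This map satisfies $\kappa_X(pj)=j^{-1}\kappa_X(p)$, and it is algebraic along local sections of $P$ over any variety mapping to $\Fl$. Call a subset $Z\subset\Fl$ {\it local} if its preimage in $P$ is $\kappa_X^{-1}(C)$ for some $X$ and some closed $J$-stable $C\subset M_X$. Write $Z^{(i)}$ for the union of the $i$-lines that meet $Z$.

\begin{lem}\label{lem:local}
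Let $Z$ be local.
\begin{enumerate}
\item[(a)] $Z$ is the zero set of a section of a vector bundle of finite rank on $\Fl$.
\item[(b)] If $Z\neq\Fl$, then some nonzero section $s$ as in Proposition \ref{prop:line} vanishes on $Z$.
\item[(c)] Each $Z^{(i)}$ is local.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\bar M\subset M_X$ be the closure of $\kappa_X(P)$. The ring of regular functions on $\bar M$ is a union of finite-dimensional $J$-modules. By Lemma \ref{lem:qa} it has a finite-dimensional submodule $U$ whose common zero set is $C\cap\bar M$. Evaluation at $\kappa_X(p)$ defines a section of $P\times^JU^*$ with zero set $Z$. This proves (a).

If $Z\ne\Fl$, then $U\neq0$, and we choose an irreducible submodule $U_0\subset U$. The corresponding section of $P\times^JU_0^*$ vanishes on $Z$. It is nonzero because $\kappa_X(P)$ is dense in $\bar M$. The pro-unipotent radical of $J$ acts trivially on $U_0$, so $U_0^*=\C_\lambda\otimes W$ for a character $\lambda$ of $T$ and a representation $W$ of $H$. The associated bundle is $\LL_\lambda\otimes\Lambda/z\Lambda$, where $\Lambda_{gI}=hW[[z]]$ for $(g,h)\in P$. This proves (b).

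For (c), choose $X'\supset P_iX$. Given $\psi\in M_{X'}$ and $pI\in P_i/I$, choose $h$ with $ho=\psi(po)$. The $J$-orbit of $h^{-1}\psi\, p|_X\in M_X$ depends only on $(\psi,pI)$. Locally $p$ and $h$ can be chosen algebraically, so the pairs for which this orbit lies in $C$ form a closed subset of $M_{X'}\times P_i/I$. Its projection $C'\subset M_{X'}$ is $J$-stable, and is closed since $P_i/I$ is projective. The local set defined by $C'$ is $Z^{(i)}$.
\end{proof}

\begin{prop}\label{prop:trivial}
The only local sets are $\emptyset$ and $\Fl$.
\end{prop}
\begin{proof}
Let $Z\neq\emptyset$ be local. We first find a projective variety all of whose translates meet $Z$. Consider all morphisms $\pi:S\to\Fl$ from irreducible varieties, and all irreducible components of $\pi^{-1}(Z)$. By Lemma \ref{lem:local}(a) and Krull's theorem, the codimensions of these components are bounded. Choose a component $S_0\subset S$ of the largest possible codimension $c$, and a point $x\in S_0$ on no other component. Cut an affine neighborhood of $x$ in $S$ by $\dim S_0$ functions forming a system of parameters on $S_0$ at $x$. Take a component through $x$, and compactify it so that $\pi$ extends. We obtain $\pi:Y\to\Fl$, where $Y$ is irreducible and projective of dimension at least $c$, and $x$ is an isolated point of $\pi^{-1}(Z)$.

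Let $\gamma:\A^1\to G(\F)$ join $1$ to $g$. Take the preimage of $Z$ under $(u,y)\mapsto\gamma(u)\pi(y)$, and a component of it through $(0,x)$. By maximality of $c$, this component has positive dimension. It is not contained in $\{0\}\times Y$, so it maps onto $\A^1$, as $Y$ is projective. Thus $g\pi(Y)$ meets $Z$ for every $g\in G(\F)$.

Now $\pi(Y)$ lies in some Schubert variety $P_{j_1}\cdots P_{j_m}/I$. Hence applying the operations $Z\mapsto Z^{(j)}$ for $j=j_m,\ldots,j_1$ in turn produces all of $\Fl$. Suppose that $Z\neq\Fl$, and consider the last proper subset in this sequence. It is local by Lemma \ref{lem:local}(c), and for some $i$ it meets every $i$-line. By Lemma \ref{lem:local}(b), this contradicts Proposition \ref{prop:line}.
\end{proof}

\begin{prop}\label{prop:homog}
For every $X$ and every $g\in G(\F)$, there is an $h\in H(\K)$ with $\phi(gx)=h\phi(x)$ for all $x\in X$.
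\end{prop}
\begin{proof}
Apply Proposition \ref{prop:trivial} to the closure of the $J$-orbit of a point of $\kappa_X(P)$. It shows that this closure contains $\kappa_X(P)$. So all points of $\kappa_X(P)$ have the same orbit closure, and $\kappa_X(P)$ is a single orbit $\Omega=J/J_0$. Let $R\subset\Omega\times\Omega$ consist of the pairs lying in the same $H(\OO)$-orbit. Since $H(\OO)$ is normal in $J$, the set $R$ is the preimage of the diagonal of the variety $J/H(\OO)J_0$. Thus $R$ is closed in $\Omega\times\Omega$. It is stable under $I\times H(\OO)\times H(\OO)$, with $I$ acting diagonally.

Fix $g_0\in G(\F)$ and consider the morphism $(\phi,\phi g_0):\Gr_G\to\Gr_{H\times H}$. Its map $\kappa_X$ takes values in $\Omega\times\Omega$. Hence the closure of $R$ defines the set
$$Z(g_0)=\{gI\mid \phi\, g_0g|_X\in H(\K)\cdot\phi\, g|_X\},$$
which is local for this morphism. By Proposition \ref{prop:trivial}, it is empty or all of $\Fl$.

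The elements $g_0$ with $Z(g_0)=\Fl$ form a subgroup $\Gamma$ of $G(\F)$. If $g^{-1}g_0g$ fixes $X$ pointwise for some $g$, then $gI\in Z(g_0)$, and so $g_0\in\Gamma$. A root element $x_\alpha(y)$ is conjugate to $x_\alpha(t^{2k}y)$, which fixes $X$ pointwise when $k$ is large. Thus $\Gamma$ contains all root elements, and $\Gamma=G(\F)$. In particular the base point of $\Fl$ lies in every $Z(g_0)$, as required.
\end{proof}

\section{The homomorphism and the plane curve}\label{sec:rho}

We now prove Theorem \ref{thm:main}. Assume that $\phi(o)=o$, and let $\fg,\fh$ be the Lie algebras of $G,H$. For a commutative $\C$-algebra $R$, the ideals of $\fg\otimes R$ are the subspaces $\fg\otimes\mathfrak a$ with $\mathfrak a$ an ideal of $R$, because $\fg$ is simple. In particular $\fg(\F)$ is simple, so every homomorphism from it to a finite-dimensional complex Lie algebra is zero.

\subsection{Vector fields}
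Let $\epsilon^2=0$. Say that $v\in\fg(\F)$ and $w\in\fh(\K)$ are {\it related on $X$} if
$$\phi((1+\epsilon v)x)=(1+\epsilon w)\phi(x)$$
as morphisms $X\times{\rm Spec}\,\C[\epsilon]\to\Gr_H$. Say that they are {\it related} if this holds for every $X$. The identity then holds for points $x$ with values in any $\C$-algebra. Taking commutators over $\C[\epsilon,\epsilon']$ shows that the related pairs form a complex Lie algebra.

The elements related to $0$ on $X$ form the intersection $\fc_X$ of the stabilizers in $\fh(\K)$ of the points $\phi(x)$, $x\in X$. This is an $\OO$-submodule of $\fh(\OO)$. Put $\fc=\bigcap_X\fc_X$.

\begin{lem}
Every $v\in\fg(\F)$ is related to some $w\in\fh(\K)$.
\end{lem}
\begin{proof}
It suffices to treat the generators $v=ye_\alpha$. Let $\gamma(u)=x_\alpha(uy)$. For $u$ in a neighborhood of $0\in\A^1$, choose $h(u)$ algebraically with $h(0)=1$ and $h(u)o=\phi(\gamma(u)o)$. By Proposition \ref{prop:homog}, the curve $u\mapsto\kappa_X(\gamma(u),h(u))$ lies in the $H(\OO)$-orbit of $\phi|_X$. Its tangent vector at $0$ is therefore induced by some $w'\in\fh(\OO)$, and $v$ is related to $h'(0)+w'$ on $X$.

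So the elements related to $v$ on $X$ form a coset of $\fc_X$. These cosets decrease as $X$ grows. They have a common element, since the finitely generated $\OO$-module $\fh(\OO)$ is linearly compact.
\end{proof}

\subsection{Splitting}
Let $\fm\subset\fh(\K)$ be the $\OO$-span of all $w$ occurring in related pairs. It is a Lie algebra over $\OO$, and $\fc$ is an ideal in it. Relatedness defines a homomorphism $\fg(\F)\to\fm/\fc$ whose image spans $\fm/\fc$ over $\OO$. Consequently
\begin{equation}\label{eq:A}
\fm/\fc\simeq\fg\otimes A
\end{equation}
for a quotient ring $A$ of $\F\otimes_\C\OO$. Let $\fd=\bigcap_kz^k\fm$ be the largest $\K$-subspace of $\fm$. It is an ideal.

\begin{lem}
We have $\fm=\fc\oplus\fd$.
\end{lem}
\begin{proof}
The module $\fm/\fd$ lies in a finite-dimensional $\K$-vector space and contains no $\K$-line. Since $\OO$ is complete, it is finitely generated. So $\fm/(\fc+z\fm)$ is a finite-dimensional complex Lie algebra spanned by the image of $\fg(\F)$, and it must be zero. Nakayama's lemma gives $\fm=\fc+\fd$.

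The module $\fc\subset\fh(\OO)$ contains no nonzero $\K$-subspace, so $[\fc,\fd]=0$. Hence the $\K$-span of $\fc\cap\fd$ is central in $\fd$, and has central image in $\fm/\fc$. By \eqref{eq:A}, this quotient has trivial center. So the $\K$-span of $\fc\cap\fd$ lies in $\fc$, and it is zero.
\end{proof}

Thus $\fg\otimes A\simeq\fd\subset\fh(\K)$. In particular $A$ is a finite-dimensional $\K$-algebra. We have obtained a homomorphism
$$\rho_*:\fg\otimes\F\to\fg\otimes A\subset\fh(\K)$$
such that every $v$ is related to $\rho_*(v)$.

\subsection{The curve}
Let $B\subset A$ be the $\OO$-subalgebra spanned by the image of $\C[[t]]$. Since $\phi(o)=o$, we have $\fg\otimes B\subset\fh(\OO)$, so $B$ is a free $\OO$-module of finite rank $m$. The ring $B/zB$ is a quotient of $\C[[t]]$, hence equals $\C[t]/(t^m)$. By Nakayama's lemma, $B=\OO[t]/(f)$ for a monic polynomial $f\equiv t^m \pmod z$.

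The element $t$ is invertible in $A$, so $f(0)\neq0$. Thus $t$ is invertible in $B[z^{-1}]\subset A$. Since $A=B[t^{-1}]$, we conclude that $A=B[z^{-1}]=\K[t]/(f)$. Finally $t^m\in zB$, so the map $\C[[t]]\to B$ is continuous, and $\F\to A$ is the natural map.

\subsection{Integration}
The group $\Res_{A/\K}G$ has Lie algebra $\fg\otimes A=\fd$. It is the semidirect product of a simply-connected semisimple group and a unipotent group. The Lie algebra of the latter is $\mathfrak u=\fg\otimes{\rm nil}(A)$. Since $\mathfrak u=[\fd,\mathfrak u]$ is a solvable ideal, it acts nilpotently in every finite-dimensional representation of $\fd$ over $\K$. The inclusion $\fd\subset\fh(\K)$ therefore integrates on each factor, giving a homomorphism $\sigma:\Res_{A/\K}G\to H_\K$. Let $\rho:G(\F)\to H(\K)$ be the resulting composite.

For $\gamma(u)=x_\alpha(uy)$ we have $\rho(\gamma(u))=\exp(u\rho_*(ye_\alpha))$. Since $ye_\alpha$ is related to $\rho_*(ye_\alpha)$, for each $x\in\Gr_G$ the morphism
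$$\A^1\to\Gr_H,\qquad u\mapsto\rho(\gamma(u))^{-1}\phi(\gamma(u)x)$$
has zero derivative everywhere, and is constant. So $\phi(gx)=\rho(g)\phi(x)$ when $g$ is a root element, and hence for all $g$. Taking $x=o$ shows that $\rho(G(\C[[t]]))\subset H(\OO)$. Thus $\rho$ is standard.

If $\rho'$ is another standard homomorphism inducing $\phi$, then its differential has the form $\rho_*+\delta$ for a homomorphism $\delta:\fg(\F)\to\fc$. Each $\fc/z^k\fc$ is finite-dimensional, so $\delta=0$. Then $\rho'$ and $\rho$ agree on root elements. This completes the proof of Theorem \ref{thm:main}. \qed

\section{Homology and symmetric functions}\label{sec:sym}

\subsection{Proof of Theorem \ref{thm:hom}}
Translations act trivially on homology, so we may assume that $\phi(o)=o$.

(a) If $\phi$ is nonconstant then $A\neq0$, and $\rho_*$ embeds $\fg$ in $\fh(\OO)$. The ideal $z\fh(\OO)$ is pro-nilpotent, so the reduction $\fg\to\fh$ is nonzero, and it integrates to $G\to H$. Conversely, a nontrivial homomorphism is nonzero on cocharacters, so it induces a nonconstant morphism.

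(b) Composing $\phi$ with the map induced by $W$, we may assume that $H=SL(n,\C)$ and $W=\C^n$. The ring $H^*(\Gr_{SL(\infty,\C)},\Q)$ is generated by the components of the Chern character of the virtual bundle
$$\TT=[z^{-c}L/\Lambda]-[z^{-c}L/L];$$
this is a form of Bott periodicity \cite{PS}. For a representation $V$ of $G$, let $\TT_V$ be the pullback of $\TT$ to $\Gr_G$. Homology is torsion-free, so it is enough to find $V$ with $\ch\phi^*\TT=\ch\TT_V$ on every $X$.

By Theorem \ref{thm:main}, the torus $T$ acts on $\K^n$ through $\rho$, preserving $L$, and $\phi^*\TT$ is $T$-equivariant. The $T$-fixed points of $\Gr_G$ are the points $t^\beta o$, for cocharacters $\beta$. The element $\rho(t^\beta)$ preserves each weight space $\K^n_\mu$, so the character of $\phi^*\TT$ at $t^\beta o$ is
\begin{equation}\label{eq:char}
\sum_\mu\val\det\big(\rho(t^\beta)|_{\K^n_\mu}\big)\,e^\mu,
\end{equation}
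where $\val z=1$. In particular, the character of $\TT_V$ is $\partial_\beta\chi_V$. Here $\chi_V$ is the character of $V$, and $\partial_\beta e^\mu=\langle\beta,\mu\rangle e^\mu$.

Let $\tau_1,\ldots,\tau_k$ be the distinct roots of $f$ in $\bar\K$. Over $\bar\K$, the reductive quotient of $\Res_{A/\K}G$ is $G^k$, and $g(t)$ maps to $(g(\tau_1),\ldots,g(\tau_k))$. The composition factors of $\bar\K^n$ are therefore external tensor products $U_1\boxtimes\cdots\boxtimes U_k$ of representations of $G$. Such a factor contributes
$$\sum_{i=1}^k\val(\tau_i)\,(\partial_\beta\chi_{U_i})\prod_{j\neq i}\chi_{U_j}$$
to \eqref{eq:char}. Since $X$ is paved by affine cells, a class in $H_T^*(X,\Q)$ is determined by its restrictions to the fixed points. So this formula computes the equivariant Chern character of $\phi^*\TT$ in terms of those of the $\TT_{U_i}$. Forgetting the torus replaces each $\chi_{U_j}$ by $\dim U_j$, and we find
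$$\ch\phi^*\TT=\sum_{i=1}^k\val(\tau_i)\ch\TT_{V_i},$$
where $V_i$ is the semisimplification of $\bar\K^n$, viewed as a representation of the $i$-th factor of $G^k$.

Because $\sigma$ is defined over $\K$, the representation $V_i$ depends only on the minimal polynomial $\varpi$ of $\tau_i$; call it $V_\varpi$. The valuations of the roots of $\varpi$ add up to the positive integer $\val\varpi(0)$. We may therefore take
\begin{equation}\label{eq:V}
V=\bigoplus_{\varpi}V_\varpi^{\oplus\val\varpi(0)},
\end{equation}
the sum being over the distinct monic irreducible factors of $f$, that is, over the branches of the curve.

(c) The algebra $H^*(\Gr_H,\Q)$ is generated by primitive classes, obtained from $H^*(BH,\Q)$ by suspending twice \cite{Bott,PS}. The space $H^*(BH,\Q)$ is spanned by components of Chern characters of representations. So $H^*(\Gr_H,\Q)$ is generated by the classes $\eta_W^*(p)$, where $W$ is a representation of $H$ and $p$ is a primitive class on $\Gr_{SL(\infty,\C)}$. By (b), $\phi^*\eta_W^*(p)=\eta_V^*(p)$, which is primitive. Thus $\phi^*$ sends a set of primitive generators to primitive elements, and is a Hopf morphism. Dually, so is $\phi_*$. \qed

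\begin{remark}
Part (a) has a finite-dimensional form. A countable inverse system of nonempty complex varieties has a nonempty limit. So if there is no nontrivial homomorphism $G\to H$, then for each $d>0$ a sufficiently large Schubert variety of $\Gr_G$ has no morphism of degree $d$ to $\Gr_H$.
\end{remark}

\begin{remark}
It is essential that $H$ have finite rank. The projective embedding $\Gr_G\subset\PP^\infty$, followed by the linear embedding $\PP^\infty\subset\Gr_{SL(\infty,\C)}$, sends the class $\xi$ of the Schubert line to $h_1$. It sends $\xi^2$ to twice a single Schur function, which is not $h_1^2$.
\end{remark}

\subsection{Uniqueness of $k$-branching}
The standard representation identifies $H_*(\Gr_{SL(n,\C)})$ with $\Lambda_{(n)}=\Z[h_1,\ldots,h_{n-1}]\subset\Sym$, and the Schubert classes with the $k$-Schur functions for $k=n-1$ \cite{Lam1,Lam2}. The branching map of \cite{Lam2} is the inclusion $\Lambda_{(n)}\subset\Lambda_{(n+1)}$. Let $p_j$ denote the power sums.

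\begin{cor}\label{cor:SL}
Let $5\leq n\leq m<2n$. A morphism $\Gr_{SL(n,\C)}\to\Gr_{SL(m,\C)}$ of degree $d$ acts on homology either by $p_j\mapsto d\,p_j$ for all $j<n$, or by $p_j\mapsto(-1)^{j-1}d\,p_j$ for all $j<n$. Both occur for every $d\geq 0$.
\end{cor}
\begin{proof}
The only nontrivial irreducible representations of $SL(n,\C)$ of dimension less than $2n$ are $\C^n$ and its dual. Moreover, at most one factor of $G^k$ can act nontrivially in dimension less than $2n$. So, up to trivial summands, \eqref{eq:V} is a multiple of $\C^n$ or of its dual. The class $\TT_V$ is additive in $V$, and \eqref{eq:char} shows that $\ch_j\TT_{V^*}=(-1)^{j-1}\ch_j\TT_V$. This gives the two formulas, and the case $j=1$ identifies the multiple with the degree. For $d>0$ they are realized by $g(t)\mapsto g(z^d)$ and by its inverse transpose.
\end{proof}

In particular, a Hopf morphism preserving Schubert positivity need not be induced by a morphism of the corresponding affine Grassmannians. The endomorphism $p_j\mapsto2^jp_j$ of $\Lambda_{(n)}$ is an example.

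\begin{cor}\label{cor:mult}
Let $5\leq n\leq m$. The multiplication $\Lambda_{(n)}\otimes\Lambda_{(n)}\to\Lambda_{(m)}$ is induced by a morphism $\Gr_{SL(n,\C)}\times\Gr_{SL(n,\C)}\to\Gr_{SL(m,\C)}$ if and only if $m\geq2n$.
\end{cor}
\begin{proof}
For $m\geq2n$, use the block diagonal embedding. Conversely, restrict such a morphism to the graph of the inverse transpose. The restriction acts by $p_1\mapsto2p_1$ and $p_2\mapsto0$. By Corollary \ref{cor:SL}, this forces $m\geq2n$.
\end{proof}

\begin{remark}
Counting rules for the Schubert structure constants of the finite flag variety of type $A$ have recently been found \cite{HY,Lam3}. We obtain no such rule for products of $k$-Schur functions. Corollary \ref{cor:mult} shows that, for $k\geq4$, these products are not pushforwards along any morphism $\Gr_{SL(k+1,\C)}\times\Gr_{SL(k+1,\C)}\to\Gr_{SL(k+1,\C)}$.
\end{remark}

\end{document}
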